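\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Rh}{\widehat{R}}
\newcommand{\ext}[1]{{\textstyle\bigwedge^{#1}}}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\SL}{SL}

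\begin{document}

\title{Noetherian generic rings for resolutions\\ of arbitrary length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine, in characteristic zero, the formats of minimal free resolutions that admit a Noetherian generic ring. In length at least four they are exactly $(f_0,3,5,m+3,m)$ and $(f_0,3,5,7,5,1)$.\\
\noindent MSC: 13D02, 13C40, 17B67\\
\noindent Keywords: free resolutions, generic ring, Weyl group, linkage
\end{abstract}

\section{Introduction}

In this paper we decide, in characteristic zero and in every length, which formats of minimal free resolutions have a Noetherian generic ring.

The \emph{format} of a finite free resolution is the list of the ranks of its modules. A resolution over a ring $\Rh$ is \emph{generic} if every resolution of the same format is its image under a ring homomorphism. When $\Rh$ is finitely generated, this is a complete structure theorem with finitely many parameters and equations, like the Hilbert--Burch theorem. Hochster \cite{H75} asked whether such a ring exists for every format, and constructed one in length two. Bruns \cite{Br84} proved that generic rings always exist if no finiteness is required.

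In length three, Weyman \cite{W18} attached to each format a graph $T_{p,q,r}$ and a generic ring, which is finitely generated exactly when the graph is a Dynkin diagram. Guerrieri and Weyman \cite{GW} computed the resulting structure maps in type $D$, and in \cite{GNW24} they and Ni used this ring to classify the perfect ideals of Dynkin format. Generic rings are not unique, so the failure of one construction does not settle Hochster's question. Ni \cite{Ni} showed that a non-Dynkin format $(1,f_1,f_2,f_3)$ has no Noetherian generic ring at all, because it carries licci ideals of unbounded complexity. He also indicated how one might treat $f_0>1$.

We prove that in length at least four the only formats with a Noetherian generic ring are
$$(f_0,3,5,m+3,m)\qquad\text{and}\qquad(f_0,3,5,7,5,1),$$
and that for these a polynomial ring suffices. In particular there is none for the format $(1,4,6,4,1)$ of the Koszul complex, and none in length six or more. We also give a direct proof for all non-Dynkin formats of length three. Together with the existence theorems of Hochster and Weyman, this gives the full classification.

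The existence part is short, and follows the constructions of three-generated ideals in \cite{BE74} and \cite{Br76}. The main work is to exclude five sequences of ranks in lengths four and five. Their truncations to length three are all Dynkin, so the known obstruction does not apply. One of them is excluded by an integral equation of unbounded degree. For the others we construct reversible operations on resolutions, or on auxiliary data, that act on degrees through an infinite Weyl group. Over a Noetherian generic ring the number of operations needed to undo a composite of them would be bounded, and a degree argument shows that it is not.

This follows the principle of \cite{Ni}. The model for the operations and for the degree argument is the generic linkage of Huneke and Ulrich \cite{HU}, whose relation to Weyl groups is described in \cite{GNW25}. Non-unique liftings are recorded by indeterminates, as with the defect variables of \cite{GW}. For the format $(1,4,6,4,1)$ we need two operations other than linkage. One uses rank two modules over a cubic algebra, objects that also occur in Bhargava's composition laws \cite{Bh}. The other uses pure spinors, as do the type $D$ structure maps of \cite{GW} and the self-dual resolutions of \cite{CGNW}. Together they produce the affine Weyl group of type $F_4^{(1)}$.

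Section \ref{sec:results} contains the statements, and Section \ref{sec:setting} the criterion for non-existence. Sections \ref{sec:pos} to \ref{sec:koszul} treat the individual formats. In Section \ref{sec:end} we assemble the classification and derive two consequences.

\section{The classification}\label{sec:results}

Throughout, $k$ is a field of characteristic zero and rings are commutative $k$-algebras. A \emph{resolution} of format $(f_0,\dots,f_n)$ is an acyclic complex
$$\FF:\ 0\longrightarrow F_n\xrightarrow{d_n}F_{n-1}\longrightarrow\cdots\longrightarrow F_1\xrightarrow{d_1}F_0,\qquad F_i=R^{f_i}.$$
Its \emph{ranks} are defined by $f_i=r_i+r_{i+1}$ and $r_{n+1}=0$. We assume $r_0\ge0$ and $r_1,\dots,r_n\ge1$.

We call the format \emph{essential} if $r_i\ge i$ for all $i<n$. By the syzygy theorem (\cite{EG}, \cite[\S9.5]{BH}), every finite minimal resolution over a Noetherian local ring has an essential format. Conversely, every essential format occurs in this way; see Lemma \ref{lem:prolong}. The other formats are treated in Corollary \ref{cor:all}.

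\begin{definition}
A resolution over $\Rh$ \emph{specializes} to a resolution over $R$ if some homomorphism $\Rh\to R$ takes the matrices of the first to those of the second. It is \emph{generic} if it specializes to every resolution of its format over a Noetherian ring. It is \emph{weakly generic} if it specializes to every resolution of its format over a regular local ring.
\end{definition}

\begin{thm}\label{thm:main}
Let $k=\CC$. For an essential format of length $n$ the following are equivalent.
\begin{enumerate}
\item There is a generic resolution over a finitely generated $\CC$-algebra.
\item There is a weakly generic resolution over a Noetherian ring.
\item One of the following holds:
\begin{itemize}
\item $n\le2$;
\item $n=3$ and $\frac1{r_1+1}+\frac1{r_2-1}+\frac1{r_3+1}>1$;
\item the format is $(f_0,3,5,m+3,m)$ with $m\ge1$, or $(f_0,3,5,7,5,1)$.
\end{itemize}
\end{enumerate}
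\end{thm}

This will follow from \cite{H75}, \cite{W18} and the next two theorems, which hold for any $k$.

\begin{thm}\label{thm:pos}
The formats $(f_0,3,5,m+3,m)$ and $(f_0,3,5,7,5,1)$ have generic resolutions over polynomial rings in finitely many variables. These also specialize to all resolutions of their format over non-Noetherian rings.
\end{thm}

\begin{thm}\label{thm:neg}
Let $r_0\ge0$ be arbitrary. There is no weakly generic resolution over a Noetherian ring when $(r_1,\dots,r_n)$ is one of the following:
\begin{itemize}
\item[(a)] $(2,2,3,1)$;
\item[(b)] $(p-1,q+1,r-1)$ with $\frac1p+\frac1q+\frac1r=1$;
\item[(c)] $(1,2,4,1)$, $(1,2,3,5,1)$ or $(1,2,3,4,2)$;
\item[(d)] $(1,3,3,1)$.
\end{itemize}
\end{thm}

The case $f_0=1$ of (b) is due to Ni \cite{Ni}.

\section{General setting}\label{sec:setting}

\subsection{Grade}

We need non-Noetherian rings in the proof of Proposition \ref{prop:crit}, so we use the notion of grade from \cite{No} and \cite[\S9.1]{BH}. The grade of a finitely generated ideal $I$ is the first degree in which the Koszul cohomology of its generators is nonzero. For a prime $\fp$, let $\depth\fp$ be the supremum of the grades of the finitely generated proper ideals of $R_\fp$. Then $\grade I=\inf\{\depth\fp:\fp\supseteq I\}$. Let $D(I)$ be the complement of the zero set of $I$. If $\grade I\ge g\ge2$, then
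\begin{equation}\label{eq:van}
H^0(D(I),\OO)=R,\qquad H^i(D(I),\OO)=0\quad\text{for }1\le i\le g-2.
\end{equation}
We call $D(I)$ \emph{big} if $\grade I\ge2$. Sections of locally free sheaves, and identities between them, extend uniquely from big open sets.

Write $I(d_i)=I_{r_i}(d_i)$ for the ideal of $r_i\times r_i$ minors and $U_i=D(I(d_i))$. A complex of the given format is acyclic if and only if $\grade I(d_i)\ge i$ for all $i$ (\cite{BE73}, \cite{No}). In that case $U_i\subseteq U_{i+1}$.

A \emph{parameter space} $\Lambda$ is a finite product of affine spaces, groups $\SL_j$ and copies of $\mathbb G_m$. We put $R[\Lambda]=R\otimes_kk[\Lambda]$.

\begin{lem}\label{lem:fibre}
Let $\fq\subset R[\Lambda]$ be a prime over $\fp\subset R$, of codimension $e$ in its fibre. Then $\depth\fq\ge\depth\fp+e$.
\end{lem}

\begin{proof}
Lift a regular system of parameters of the local ring of the fibre. The lift is a regular sequence in $R[\Lambda]_\fq$ with quotient flat over $R_\fp$ \cite[11.3.8]{EGA}. Adjoining it to an ideal of $R_\fp$ raises the grade by $e$.
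\end{proof}

We use this lemma whenever we estimate a grade by counting codimensions in fibres.

\subsection{Prolonging a complex}

Let $0\le i<n$. A \emph{tail} is a complex $0\to F_n\to\cdots\to F_i$ with $\grade I(d_j)\ge j$ for $j>i$. For $i=0$ this is a resolution. Suppose $i\ge1$ and put $E_i=\coker d_{i+1}$. On the big open set $U_{i+1}$ the module $E_i$ is locally free of rank $r_i$, and the bases trivialize its determinant. The wedge product therefore gives a surjection $\ext{r_i-1}F_i\to E_i^*$ on $U_{i+1}$. It extends to a map
$$\pi_i:\ext{r_i-1}F_i\longrightarrow E_i^*=\ker d_{i+1}^*\subseteq F_i^*,$$
which is multiplication by the multiplier $a_{i+1}$ of \cite{BE74}. By uniqueness of the extension, $\pi_i$ commutes with every ring homomorphism that takes the tail to a tail.

\begin{lem}\label{lem:prolong}
Assume that the format is essential. Let $\rho:F_{i-1}^*\to E_i^*$ be any map, and let $X:F_{i-1}^*\to\ext{r_i-1}F_i$ be a matrix of indeterminates. Then $d_i^*=\rho+\pi_iX$ prolongs the tail to a tail over $R[X]$.
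\end{lem}

\begin{proof}
Primes outside $U_{i+1}$ have depth greater than $i$. In the fibre over a point of $U_{i+1}$, the map $d_i$ is a generic map $E_i\to F_{i-1}$. It drops rank in codimension $r_{i-1}+1\ge i$.
\end{proof}

\subsection{A criterion for non-existence}

A \emph{problem} consists of finitely many unknowns and finitely many conditions of the form $P\in\mathfrak a$ or $\grade\mathfrak a\ge g$. Here $P$ is a polynomial in the unknowns and $\mathfrak a$ is an ideal of such polynomials, possibly zero. A \emph{solution} over $R$ gives the unknowns values in $R$ so that the conditions hold in $R$. For example, the resolutions of a given format are the solutions of a problem. A homomorphism $\varphi:R\to S$ is \emph{admissible} for a solution $\sigma$ if $\varphi\sigma$ is again a solution.

\begin{definition}\label{def:move}
A \emph{move} from a problem $\PP$ to a problem $\PP'$ assigns to each solution $\sigma$ of $\PP$ a set of solutions of $\PP'$ over the same ring, called the \emph{partners} of $\sigma$. We require a parameter space $\Lambda$ and a construction that produces, from each $\sigma$ over $R$, a solution $\tilde\sigma$ of $\PP'$ over $R[\Lambda]$ such that for every admissible $\varphi:R\to S$:
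\begin{enumerate}
\item $\varphi\tilde\sigma$ is a partner of $\varphi\sigma$ over $S[\Lambda]$;
\item every partner of $\varphi\sigma$ over $S$ is the value of $\varphi\tilde\sigma$ at a point of $\Lambda(S)$.
\end{enumerate}
We call $\tilde\sigma$ a \emph{generic partner}. A move from $\PP$ to itself is \emph{symmetric} if being partners is a symmetric relation.
\end{definition}

Our generic partners are built from three kinds of steps:
\begin{itemize}
\item[(i)] extending a uniquely determined section from a big open set;
\item[(ii)] taking the general solution of a linear system, that is, a particular solution plus a combination with indeterminate coefficients of generators for the kernel;
\item[(iii)] applying the generic element of a group $\SL_j$.
\end{itemize}
The generators in (ii) will be given by the same formulas over every ring. An admissible homomorphism then takes one instance of the construction to another. So Definition \ref{def:move} is satisfied once we know that the steps account for all choices and that the outcome is a solution.

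An \emph{invariant} $J$ of a problem assigns to each solution $\sigma$ over $R$ an ideal $J(\sigma)\subseteq R$, with $J(\varphi\sigma)=J(\sigma)S$ for all admissible $\varphi:R\to S$. Let $\Phi$ be a move from $\PP$ to $\PP'$ and let $J$ be an invariant of $\PP'$. Define $\Phi^*J(\sigma)$ to be the smallest ideal $I\subseteq R$ with $J(\tilde\sigma)\subseteq IR[\Lambda]$. It is generated by the coefficients of generators of $J(\tilde\sigma)$ in a $k$-basis of $k[\Lambda]$. Two generic partners of $\sigma$ are images of each other under $R$-algebra maps, so this ideal does not depend on $\tilde\sigma$. Since $\varphi\tilde\sigma$ is a generic partner of $\varphi\sigma$, the rule $\Phi^*J$ is an invariant of $\PP$. Moreover,
\begin{equation}\label{eq:partner}
J(\sigma')\subseteq\Phi^*J(\sigma)\quad\text{for every partner $\sigma'$ of $\sigma$.}
\end{equation}

Now let $\ft$ be a finite dimensional $\QQ$-vector space. A problem is \emph{graded} if each unknown has a \emph{weight} in $\ft^*$ and all the conditions are homogeneous. A solution over a $\ft^*$-graded ring is \emph{homogeneous} if the value of each unknown is homogeneous of degree equal to its weight. For $\lambda\in\ft$, a solution over $R$ has \emph{type} $\lambda$ if:
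\begin{itemize}
\item $R$ has a $\QQ$-grading in which the value of each unknown of weight $\chi$ is homogeneous of degree $\chi(\lambda)$;
\item some homomorphism $R\to k$ kills all homogeneous elements of nonzero degree.
\end{itemize}

Steps (i) and (ii) can be carried out homogeneously, and the new indeterminates can be sent to $0\in k$. In step (iii) the group acts on a free module with a graded basis. We may grade $k[\SL_j]$ so that the new basis has the degrees of the old one, permuted in any way we like. Evaluation at the corresponding signed permutation matrix then kills the elements of nonzero degree. This is how we shall change the type of a solution.

\begin{prop}\label{prop:crit}
Let $\PP$ be a graded problem with finitely many symmetric moves. Let $\sigma_0$ be a solution over $k$, and call \emph{descendants} the solutions obtained from it by repeatedly passing to generic partners. Let $J_0$ be the invariant generated by some of the unknowns, with $J_0(\sigma_0)=k$. Fix a format and assume the following.
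\begin{itemize}
\item[(A)] For each move, $k[\Lambda]$ has a $\ft^*$-grading for which homogeneous solutions have homogeneous generic partners. There is $\lambda^*\in\ft$ on which all degrees occurring in these rings $k[\Lambda]$ are $\le0$, and on which the weights of the generators of $J_0$ are $>0$.
\item[(B)] The types of the descendants do not lie in a finite union of linear hyperplanes of $\ft$.
\item[(C)] There is a move from the resolutions of this format to $\PP$ such that each descendant, defined over $R$ say, is a partner of a resolution over some $R[\Lambda']$.
\end{itemize}
Then the format has no weakly generic resolution over a Noetherian ring.
\end{prop}

\begin{proof}
Let $J_N$ be the sum of the invariants $\Phi_1^*\cdots\Phi_j^*J_0$ over all sequences of $j\le N$ of the symmetric moves. These invariants form an increasing chain. By \eqref{eq:partner} and symmetry, $J_M(\tau)$ is the unit ideal if $\tau$ is a descendant reached in at most $M$ steps.

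Suppose that $\FF$ is weakly generic over a Noetherian ring $\Rh$. Let $\sigma$ be its generic partner over $\Rh[\Lambda]$ for the move in (C). Choose $N$ with $J_N(\sigma)=J_M(\sigma)$ for all $M\ge N$.

Let $\Theta$ be the set of types of descendants. For $\lambda\in\Theta$ choose a descendant $\tau_\lambda$ of that type over a ring $R_\lambda$, and let $\mathfrak m_\lambda$ be the kernel of $R_\lambda\to k$. Let $S$ be the localization of $R_\lambda[\Lambda']$ at a maximal ideal over $\mathfrak m_\lambda$. This is a regular local ring, and over it $\tau_\lambda$ is a partner of a resolution. That resolution is a specialization of $\FF$, so some homomorphism $\Rh[\Lambda]\to S$ takes $\sigma$ to $\tau_\lambda$. Hence $J_N(\tau_\lambda)S=J_M(\tau_\lambda)S=S$ for large $M$, and
\begin{equation}\label{eq:unit}
J_N(\tau_\lambda)\not\subseteq\mathfrak m_\lambda\qquad\text{for all }\lambda\in\Theta.
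\end{equation}

Consider the $\ft^*$-graded ring
$$\mathcal R=\bigoplus_{\chi\in\ft^*}\ \prod_{\lambda\in\Theta}(R_\lambda)_{\chi(\lambda)}.$$
Membership in a finitely generated homogeneous ideal and vanishing of Koszul cohomology are tested degree by degree, and both pass to products. So the $\tau_\lambda$ are the projections of one homogeneous solution $\tau$ over $\mathcal R$. By (A), the ideal $J_N(\tau)$ is generated by finitely many homogeneous elements whose degrees $\chi_1,\dots,\chi_s$ are positive on $\lambda^*$. In particular each $\chi_i$ is nonzero. The images of these elements generate $J_N(\tau_\lambda)$. By \eqref{eq:unit}, every $\lambda\in\Theta$ satisfies $\chi_i(\lambda)=0$ for some $i$. This contradicts (B).
\end{proof}

The next lemma supplies (B). We use the terminology of \cite{Kac}.

\begin{lem}\label{lem:weyl}
Let $\alpha_i\in\ft^*$ and $\alpha_i^\vee\in\ft$ be linearly independent families whose pairings form a generalized Cartan matrix. Let $W$ be generated by the reflections $\lambda\mapsto\lambda-\alpha_i(\lambda)\alpha_i^\vee$, and let $\lambda_0\in\ft$. Consider the vectors $\gamma\alpha_i^\vee$ such that $\gamma\in W$ and $i$ lies in an untwisted affine subdiagram whose null root $\delta$ satisfies $\delta(\gamma^{-1}\lambda_0)\ne0$. If these vectors and $\lambda_0$ span $\ft$, then $W\lambda_0$ does not lie in a finite union of linear hyperplanes.
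\end{lem}

\begin{proof}
The Weyl group of such a subdiagram contains the unipotent transformations
$$t_\beta(\lambda)=\lambda+\delta(\lambda)\beta-\Big((\lambda|\beta)+\tfrac12(\beta|\beta)\delta(\lambda)\Big)\delta^\vee,$$
where $\delta^\vee$ is the null coroot and $\beta$ runs over the finite coroot lattice \cite[\S6.5]{Kac}. If $\delta(\lambda)\ne0$, the span of the $t_\beta(\lambda)$ contains all coroots of the subdiagram. Let $\Gamma$ be generated by the unipotent elements of $W$. It follows that $\Gamma\lambda_0$ spans $\ft$. The Zariski closure of $\Gamma$ is connected, so the closure of $\Gamma\lambda_0$ is irreducible. If it lay in a finite union of hyperplanes, it would lie in one of them.
\end{proof}

\section{Formats $(f_0,3,5,m+3,m)$ and $(f_0,3,5,7,5,1)$}\label{sec:pos}

We prove Theorem \ref{thm:pos} by computing the cokernels of the maps $\pi_i$.

\begin{lem}\label{lem:pi}
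\begin{enumerate}
\item Consider a resolution of length at least three. If $r_1=1$, then $\pi_1$ is an isomorphism. If $r_2=2$, then $\pi_2$ induces an isomorphism $E_2\to E_2^*$.
\item If a tail has $r_{n-1}=n-1$, then $\pi_{n-1}$ is onto.
\item For a tail $0\to F_5\to F_4\to F_3$ with $r_3=3$, put $H=H^4(U_5,\OO)$. There is an isomorphism
$$\coker\pi_3\cong\ker\big(H\otimes\ext2F_5\to H\otimes F_5\otimes F_4\big),$$
compatible with homomorphisms that take the tail to a tail.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The modules $E_1^*$, $E_2^*$ and $E_2\cong\ker d_1$ are kernels of maps of free modules. So they equal their modules of sections on any big open set, and the claims hold on $U_2$.

(2) Let $F'\to F$ be an injective map of free modules whose cokernel $E$ has rank $r$ and whose maximal minors have grade at least $r+1$. Where it splits, the sequence
\begin{equation}\label{eq:wedge}
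0\to S^{r-1}F'\to\cdots\to F'\otimes\ext{r-2}F\to\ext{r-1}F\to E^*\to0
\end{equation}
is exact. By \eqref{eq:van} it remains exact on taking sections, so it is exact over $R$. Apply this to $d_n$.

(3) The second exterior power of the tail gives a complex
$$0\to\ext2F_5\to F_5\otimes F_4\to(F_5\otimes F_3)\oplus S^2F_4\to F_4\otimes F_3\to\ext2F_3\to E_3^*\to0.$$
Locally on $U_5$ the module $F_5$ splits off, and this complex is the sum of a split exact complex and of \eqref{eq:wedge} with $r=3$. So it is exact on $U_5$. Break it into short exact sequences and use $H^i(U_5,\OO)=0$ for $i=1,2,3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos}]
The ranks are $(1,2,3,m)$ or $(1,2,3,4,1)$. Let $d_n$ be a matrix of indeterminates, so that $\grade I(d_n)=n$. Apply Lemma \ref{lem:prolong} repeatedly with $\rho=0$. We obtain a resolution over a polynomial ring with $d_i^*=\pi_iX_i$ for $i<n$.

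Given any resolution of the same format, all its maps $\pi_i$ are onto by Lemma \ref{lem:pi}; in length five we use $\ext2F_5=0$. So we can assign values to $d_n,X_{n-1},\dots,X_1$ in turn to recover its differentials.
\end{proof}

\section{Format $(f_0,4,5,4,1)$}\label{sec:2231}

\begin{proof}[Proof of Theorem \ref{thm:neg}(a)]
Let $\FF$ be a resolution with ranks $(2,2,3,1)$ over a Noetherian ring $\Rh$. Let $x\in F_3$ be the column of $d_4$ and $b\in F_1^*$ the first row of $d_1$. By Lemma \ref{lem:pi}(1) there is $B:F_1^*\to F_2$ with $\pi_2B=d_2^*$, and $Bb=d_3y$ for some $y\in F_3$. The linear form $\rho_0=\det(B\,|\,d_3(\cdot))$ on $F_3$ kills $x$ and $y$.

Suppose that a form $\rho_j$ kills $x$ and $y$. Since the entries of $x$ have grade at least four, $\rho_j=\kappa_j(x,\cdot)$ for an alternating form $\kappa_j$. Then $\rho_{j+1}=\kappa_j(y,\cdot)$ also kills $x$ and $y$. This defines an infinite sequence. As $\Rh$ is Noetherian, there is a relation
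\begin{equation}\label{eq:integral}
\rho_N=a_{N-1}\rho_{N-1}+\dots+a_0\rho_0 .
\end{equation}
We construct a resolution to which $\FF$ cannot specialize.

Choose disjoint lines in $\mathbb P^3$, none contained in $z_4=0$, with ideals $\fp_i=(p_i,q_i)\subset k[z_1,\dots,z_4]$ for $0\le i\le N$. Put $x=(z_1^d,\dots,z_4^d)$. For large $d$, forms of degree $d$ can be prescribed independently on the first order neighbourhoods of the lines. So there is a vector $y'$ of forms with
$$y'\equiv i\,x+z_4^{d-1}(p_i,q_i,0,0)\pmod{\fp_i^2}\qquad(0\le i\le N).$$
After localizing at $\fp_i$, the first two entries of $y'-(y'_4/x_4)x$ generate $\fp_i$, and the third is a combination of them. Hence some linear form kills $x$ and $y'$ and is nonzero modulo $\fp_i$. Clear denominators, take a general $k$-linear combination over $i$, and divide by the greatest common divisor of the entries. We get a form $\rho$ that kills $x$ and $y'$, is nonzero modulo every $\fp_i$, and has $\grade I_1(\rho)\ge2$.

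Adjoin four generic alternating forms $\eta_1,\dots,\eta_4$. Let $d_4=x$, and let $d_3$ have the rows $\rho,\eta_1(x,\cdot),\dots,\eta_4(x,\cdot)$. Where $x\ne0$, the matrix $d_3$ drops rank in fibre codimension three if $\rho\ne0$, and two if $\rho=0$. So $\grade I(d_3)\ge3$. Let $B'$ be the inclusion of the last four coordinates of $F_2$, and put $d_2^*=\pi_2B'$. This has rank two on $U_3$ wherever $\rho\ne0$, so $\grade I(d_2)\ge2$. The vector $b=(\eta_j(x,y'))_j$ is nonzero and satisfies $B'b=d_3y'$, so $d_2^*b=0$. Complete it to a matrix $d_1$ of rank two with first row $b$ and $d_1d_2=0$. Localizing at the origin gives a resolution over a regular local ring $(R,\mathfrak m)$.

Suppose that $\FF$ specializes to it, and use the same letters for the images of $B$, $y$, $\rho_j$ and $a_j$. Then $B=B'+d_3h$ for some $h$, and so $y=y'+hb+fx$ for some $f\in R$. Modulo $\fp_i$ we have $b=0$. Thus $y\equiv(i+f)x$ and $\rho_j\equiv(i+f)^j\rho_0$ modulo $\fp_i$.

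The entries of $d_3$ lie in $\mathfrak m$, so $B$ is a split injection. Moreover $\im B+\im d_3=\im B'+\im d_3$, which is all of $F_2$ after localizing at $\fp_i$. Hence $\rho_0$ is nonzero modulo $\fp_i$. By \eqref{eq:integral}, the residues of $f,1+f,\dots,N+f$ in $R/\mathfrak m$ are $N+1$ distinct roots of a monic polynomial of degree $N$. This is impossible.
\end{proof}

\section{Formats of length three}\label{sec:three}

\begin{proof}[Proof of Theorem \ref{thm:neg}(b)]
We apply Proposition \ref{prop:crit}. The unknowns are the entries of $d_3:R^{r-1}\to R^{q+r}$ and $d_2:R^{q+r}\to R^{p+q}$. Let $L$ consist of the first $q$ rows of $d_2$, and let $l_1,\dots,l_p$ be the other rows. The conditions are
$$d_2d_3=0,\qquad\grade I(d_3)\ge3,\qquad\grade I(d_2)\ge2,\qquad\grade I_q(L)\ge2.$$

\emph{The first move.} The partners of $(d_3,d_2)$ are the solutions $(d_3,gd_2)$ with $g\in\SL_{p+q}(R)$. Over $U_2$, any $q$ rows of the generic $gd_2$ are dependent in codimension two. So the generic $g$ gives a generic partner. This did not use the condition on $L$, so it also defines a move from resolutions. A descendant is defined over a domain, and any $d_1$ of rank $p-1$ with $d_1d_2=0$ completes it to a resolution. This proves (C).

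\emph{The second move.} An \emph{extension} of a solution consists of a matrix $D=(d_3\,|\,z)$ with one more column, scalars $\Delta_j$, and $r\times(q+r)$ matrices $h_j$ with last row $l_j$, such that
$$LD=0,\qquad h_jD=\Delta_j\cdot\mathrm{id},\qquad\det(D\,|\,u)=\det(Lu)\ \text{ for all }u:R^q\to F_2.$$
For $g\in\SL_r(R)$, the matrices $Dg$, $L$ and $g^{-1}h_j$ satisfy the same equations and determine a new pair $(d_3',d_2')$. The solutions obtained in this way are the partners. This relation is symmetric.

We describe all extensions. On $U_3$ the determinant equation defines $z$ as a section of $E_3$, namely the vector of signed maximal minors of $L|_{E_3}$. In particular $Lz=0$. Since $H^1(U_3,\OO)=0$, this section lifts to $F_2$, uniquely up to $\im d_3$. Necessarily $\Delta_j=l_jz$. Up to sign, the adjugate of $(L,l_j):E_3\to\OO^{q+1}$ has the form $(k_j\,|\,z)$ with $k_jL+zl_j=\Delta_j$ on $E_3$. Lift $k_j$ to $F_2$. Then $\Delta_j-k_jL-zl_j=d_3h_j'$ for some $h_j'$, and $h_j'$ serves as the first $r-1$ rows of $h_j$. Finally $I_r(D)=I_q(L)$ has grade at least two, so the complex $0\to R^q\xrightarrow{L^*}F_2^*\xrightarrow{D^*}R^r$ is acyclic. Thus $h_j'$ is unique up to adding combinations of the rows of $L$.

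Take the general extension and the generic $g$. Over the big open set where $d_2$ has rank $q+1$ and $L$ has rank $q$, the matrix $D$ is injective and some $\Delta_j$ is nonzero. There $d_3'$ and $d_2'$ have ranks $r-1$ and $q+1$ for all values of the parameters. Over any other prime of depth two, $d_3'$ has rank $r-1$ at $g=1$. So $(d_3',d_2')$ is a solution.

\emph{Weights.} Give the rows of $d_2$ the weights $a_1,\dots,a_{p+q}$ and the columns of $d_3$ the weights $b_1,\dots,b_{r-1}$. These are the coordinates on $\ft$. Then $z$ has weight $b_r=a_1+\dots+a_q-b_1-\dots-b_{r-1}$. Let $J_0=I_1(d_3)$, and let $\lambda^*$ be given by $a_i=1/q$ and $b_j=1/r$. Then also $b_r=1/r$, and all parameters have degree zero on $\lambda^*$. This proves (A).

The first move permutes the $a_i$, and the second permutes $b_1,\dots,b_r$. Exchanging $b_{r-1}$ and $b_r$ adds $b_r-b_{r-1}$ to each of $b_{r-1},a_{q+1},\dots,a_{q+p}$ and fixes the other coordinates. So the set of types is stable under reflections with the simple roots $a_{i+1}-a_i$ and $b_{j+1}-b_j$. These form two chains, joined by an edge from $a_{q+1}-a_q$ to $b_r-b_{r-1}$. This is the affine diagram $T_{p,q,r}$. The roots are independent, as are the coroots, and the coroots span a hyperplane.

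Let $\sigma_0$ be a solution over $k$ in which the last $p-1$ rows of $d_2$ vanish. It has the type $\lambda_0$ with $a_i=1$ for $i>q+1$ and all other coordinates zero. Exactly one simple root is nonzero on $\lambda_0$, so $\delta(\lambda_0)\ne0$. In particular $\lambda_0$ is not in the span of the coroots. Lemma \ref{lem:weyl} gives (B).
\end{proof}

\section{Formats $(f_0,3,6,5,1)$, $(f_0,3,5,8,6,1)$ and $(f_0,3,5,7,6,2)$}\label{sec:link}

Here the moves are a form of linkage that needs no perfection hypothesis.

\subsection{The linkage problem}

Let $(c,d,t)$ be $(4,1,5)$ or $(5,1,3)$. The unknowns are $x\in R^c$, $z\in R^d$ and $u\in R^t$. The conditions are
$$\grade(x)\ge c,\qquad z_iu_j\in(x)\quad\text{for all }i,j.$$
Put $y=(x,z)$, and compute the Koszul cohomology $H^\bullet(y)$ on $\bigwedge R^{c+d}$ with the differential $y\wedge\cdot$. Since $H^i(x)=0$ for $i<c$, taking the coefficient of $e_1\wedge\dots\wedge e_c$ gives an isomorphism $H^c(y)\cong\big((x):(z)\big)/(x)$. So there are cocycles $\omega_j\in\ext cR^{c+d}$ in which this coefficient is $u_j$.

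Two choices of $\omega_j$ differ by a coboundary $y\wedge\eta$. The part of $\eta$ in $\ext{c-1}R^c$ is killed by $x$, so it equals $x\wedge\zeta$, and subtracting $y\wedge\zeta$ removes it. Thus the ambiguity is generated by the $y\wedge e_I$ with $|I|=c-1$ and $I\not\subseteq\{1,\dots,c\}$.

For $g\in\SL_{c+d}(R)$, the vector $gy$ and the cocycles $g\omega_j$ determine a new triple $(x',z',u')$ with $z_i'u_j'\in(x')$. The solutions so obtained are the partners for the first move. For the generic $g$, the vector $x'$ vanishes in codimension $c$ over every point where $y\ne0$. So we get a generic partner. The second move is the same with $z$ and $u$ exchanged. Both moves are symmetric.

Give $y_i$ the weight $a_i$ and $u_j$ the weight $b_j$, and let $J_0=(x)$. Condition (A) holds with $\lambda^*=(1,\dots,1)$, on which all parameters have degree zero. Exchanging $x_c$ and $z_1$ swaps $a_c$ and $a_{c+1}$ and adds $a_{c+1}-a_c$ to every $b_j$. Exchanging $x_c$ and $u_1$ has the symmetric effect. The simple roots are $a_{i+1}-a_i$, $b_1-a_c$ and $b_{j+1}-b_j$. Their diagram is $T_{c-1,d+1,t+1}$, with centre $a_c-a_{c-1}$. It is affine in both cases. The roots are independent, as are the coroots, and the coroots span a hyperplane.

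Let $\sigma_0$ have $x_1=1$ and all other entries zero. It has type $\lambda_0=(0,1,\dots,1)$, on which exactly one simple root is nonzero. Lemma \ref{lem:weyl} gives (B).

\subsection{Passing to resolutions}

\begin{proof}[Proof of Theorem \ref{thm:neg}(c)]
It remains to check (C). We take $c=n$, and let $y\in R^{c+1}$ be the first column of $d_n$. We first define an index $i$ and a natural map
$$\theta:E_i^*\longrightarrow H^c(y)$$
that kills the image of $\pi_i$.

For the ranks $(1,2,4,1)$ and $(1,2,3,5,1)$, let $i=n-1$. Under $F_i^*\cong\ext cR^{c+1}$, the module $E_i^*$ consists of the cocycles and $\im\pi_i$ of the coboundaries. Let $\theta$ be the class map, which is onto.

For the ranks $(1,2,3,4,2)$, let $i=3$. The module $H$ of Lemma \ref{lem:pi}(3) is the fifth \v Cech local cohomology of $R$ along $I(d_5)$, and the lower ones vanish. Since $I(d_5)\subseteq(y)$, tensoring the Koszul complex of $y$ with this \v Cech complex does not change its cohomology. Hence $H^5(y)$ is naturally the submodule of $H$ killed by $y$. Lemma \ref{lem:pi}(3) identifies $\coker\pi_3$ with the submodule killed by all entries of $d_5$. This defines $\theta$, and $\theta$ is onto if $I_1(d_5)=(y)$.

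Let $\rho_1,\dots,\rho_t$ be the first rows of $d_i$. The partners of a resolution are the solutions determined by $(gy,g\omega_1,\dots,g\omega_t)$, where $g\in\SL_{c+1}(R)$ and $\omega_j$ represents $\theta(\rho_j)$. Adding generic coboundaries and taking the generic $g$ gives a generic partner.

Now take a descendant, with its vector $y$ and cocycles $\omega_j$. In the first two cases put $d_n=y$. In the third put $d_5=(y\,|\,Xy)$ with $X$ a generic square matrix. This drops rank in codimension five where $y\ne0$, so it is a tail, and we obtain $d_4$ from Lemma \ref{lem:prolong}. In every case $\theta$ is onto. Choose $\rho_j$ with $\theta(\rho_j)=[\omega_j]$, and complete them by zero rows to a map $\rho$. Apply Lemma \ref{lem:prolong} with this $\rho$, and then with $\rho=0$ until a resolution is reached. Since $\theta\pi_i=0$, the descendant is a partner of this resolution.
\end{proof}

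\section{Format $(f_0,4,6,4,1)$}\label{sec:koszul}

This section proves Theorem \ref{thm:neg}(d). For a linear form $\phi$ we write $\partial_\phi$ for the Koszul differential given by contraction with $\phi$.

Let $V=R^5$, $F=R^6$ and $P=R^3$. The unknowns of our problem are a form $v\in V^*$, maps $w:F\to V$ and $c:P\to F$, and an endomorphism $m$ of $V$ \emph{taken modulo scalars}. We require that
\begin{equation}\label{eq:B}
0\longrightarrow P\xrightarrow{\ c\ }F\xrightarrow{\ w\ }V\xrightarrow{(v,\,vm)}R^2
\end{equation}
is a complex, that $vm^2w=0$, and that
$$\grade I_3(c)\ge3,\quad\grade I_1(v)\ge3,\quad\grade I_3(w)\ge2,\quad\grade I_2(v,vm)\ge2.$$
Then \eqref{eq:B} is acyclic, and $K=\im w=\ker(v,vm)$ is stable under $m$. Let $\Omega$ be the big open set on which \eqref{eq:B} is split exact, including surjectivity on the right. We call a solution \emph{strong} if moreover
$$\grade I_1(v)\ge4\qquad\text{and}\qquad\grade I_1(w)\ge3.$$

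\subsection{The move given by a cubic algebra}

Put $E=V\oplus Re_6$. A \emph{cubic datum} consists of:
\begin{itemize}
\item an endomorphism $T$ of $E$ and a monic cubic $p(t)$ with $p(T)=0$;
\item a map $c:P\to F$;
\item an $\OO$-linear isomorphism $\beta:\coker c\to\bigwedge^2_\Sigma E$, defined over a big open set on which $E$ is locally free of rank two over $\Sigma=\OO[t]/(p)$.
\end{itemize}
We identify data that differ by a translation of $t$ or by shrinking the big open set. The group $\SL(E)$ acts on cubic data.

For $\ell\in E^*$, let $\hat\ell:E\to\Sigma$ be the unique $\Sigma$-linear map whose coefficient of $t^2$ is $\ell$. Its kernel is that of $(\ell,\ell T,\ell T^2)$, and the two maps are onto at the same points. Put $w_\ell=\partial_{\hat\ell}\,\beta:F\to E$. This map is linear in $\ell$ and extends over $R$.

Take $\ell=e_6^*$, put $w=w_\ell$, and write $Te=me+v(e)e_6$ for $e\in V$. Then $\ker\hat\ell=\ker(v,vm)$, and this submodule is $T$-stable. So $(v,m,w,c)$ satisfies the equations of our problem. On the given open set, \eqref{eq:B} is split exact wherever $\hat\ell$ is onto. We say that $(v,m,w,c)$ \emph{comes from} the datum.

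\begin{lem}\label{lem:cubic}
A solution comes from a cubic datum if and only if $m|_K$ is a cyclic endomorphism at every point of some big open set $\Omega'\subseteq\Omega$. The datum is then unique.
\end{lem}

\begin{proof}
If the datum exists, then $K\cong\bigwedge^2_\Sigma E$ is an invertible $\Sigma$-module on a big open set. So $m|_K$ is cyclic there, with characteristic polynomial $p$.

Conversely, let $p$ be the characteristic polynomial of $m|_K$. Locally on $\Omega'$ choose $e\in V$ with $v(e)=0$ and $vm(e)=1$. We must have $Te=me$ and $T^2e=m^2e+e_6$. So the equation $p(T)e=0$ determines $Te_6$ uniquely. The result does not depend on $e$, because $p(m)$ kills $K$. Now
$$E=K\oplus\langle e,Te,T^2e\rangle\cong K\oplus\Sigma.$$
Hence $p(T)=0$ and $E$ is locally free of rank two over $\Sigma$. The map $\partial_{\hat\ell}$ identifies $\bigwedge^2_\Sigma E$ with $K$, so $w$ determines $\beta$. Finally $T$ and $p$ extend from $\Omega'$ to $R$.
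\end{proof}

For $h:V\to F$, replacing $m$ by $m+wh$ takes solutions to solutions. We call this a \emph{homotopy}. Two solutions are partners for the \emph{first move} if, up to homotopy, they come from cubic data in the same $\SL(E)$-orbit.

\begin{lem}\label{lem:move1}
This is a symmetric move, and generic partners of strong solutions are strong.
\end{lem}

\begin{proof}
Apply the generic homotopy. In each fibre over $\Omega$, the map $m|_K$ becomes a generic $3\times3$ matrix, which is non-cyclic in codimension three. So Lemma \ref{lem:cubic} gives a datum over $R[h]$, with $\Omega'$ the cyclic locus. Apply the generic element of $\SL(E)$, and then another generic homotopy. We check the grade conditions, where now $\ell$ runs over all nonzero forms.

The map $c$ is unchanged. Over $\Omega'$, the map $\hat\ell$ fails to be onto in codimension two, so the new complex is split exact on a big open set. The new $v$ vanishes exactly when $\ell$ is an eigenvector of $T^*$. This has codimension four over $\Omega'$. It has codimension at least one wherever the old $v$ is nonzero, since $T$ is not scalar there. So the new $v$ has grade at least three, and we have a solution.

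Suppose that the given solution is strong. Let $\fq\notin\Omega'$ be a prime of $R[h]$ of depth two. By Lemma \ref{lem:fibre}, it is the generic point of the fibre over a prime $\fp$ of depth two. Both $v$ and $w$ are nonzero at $\fp$, so $m+wh$ does not act on $\ker v$ as a scalar at $\fq$. If $T-a$ had rank at most one there for a scalar $a$, it would vanish on $\ker v$, because its last row restricts to $v\ne0$ on $V$. Hence the eigenvectors of $T^*$ have codimension at least two over $\fq$. Over primes of depth three they have codimension at least one. So the new $v$ has grade at least four.

Finally, $w_\ell\ne0$ for all $\ell\ne0$ over $\Omega'$, and $w_{e_6^*}\ne0$ at all primes of depth two. So the new $I_1(w)$ has grade at least three.
\end{proof}

\subsection{Pure spinors}

Let $N$ and $M$ be locally free of rank four, with trivialized determinants. The wedge product makes $\ext2N$ and $\ext2M$ quadratic modules. For $C:\ext2M\to F$ and a local basis $u_i$ of determinant one, put $C_{ij}=C(u_i\wedge u_j)$ and
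$$\Pf(C)=C_{12}C_{34}-C_{13}C_{24}+C_{14}C_{23}\in S^2F.$$
This is the image of the dual quadratic form. In particular, the Pfaffian of any map that kills a Lagrangian subbundle is zero.

Let $\psi=(A,C):\ext2N\oplus\ext2M\to F$ be onto, with $\Pf(A)+\Pf(C)=0$. Then $\ker\psi$ is Lagrangian. We use the following standard facts \cite[Chapter III]{Ch}. The spin module of $\ext2N$ is $N\oplus N^*$, where $a\in\ext2N$ takes $\phi\in N^*$ to $\partial_\phi a$. The spin module of the sum is the graded tensor product $\mathbb S=(N\oplus N^*)\otimes(M\oplus M^*)$, with $N$ and $M$ even. A Lagrangian annihilates a unique line subbundle of $\mathbb S$, and this line is locally homogeneous for the parity.

A \emph{spinor} for $\psi$ is a generator $s$ of the line annihilated by $\ker\psi$ that lies in $(N^*\otimes M)\oplus(N\otimes M^*)$. Clifford multiplication on $s$, followed by projection, factors through $\psi$ and gives a map $\mathbf w:F\to N\otimes M$. Let $e\in M^*$ be nowhere zero and put $P_e=\ext2\ker e$. Contracting the first component of $s$ and the map $\mathbf w$ with $e$ gives $s_e\in N^*$ and $\mathbf w_e:F\to N$. By construction
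\begin{equation}\label{eq:spin}
\mathbf w_eA=\partial_{s_e},\qquad\mathbf w_eC(P_e)=0.
\end{equation}

\begin{lem}\label{lem:spin}
Suppose that $C$ is a split injection on $P_e$. Then $\bar A:\ext2N\to F/C(P_e)$ is onto. The map $s\mapsto s_e$ is a bijection from the spinors for $\psi$ to the nowhere zero forms $\phi\in N^*$ with $\ker\bar A=\ext2\ker\phi$. For each spinor, $\mathbf w_e$ induces an isomorphism $F/C(P_e)\to\ker s_e$.
\end{lem}

\begin{proof}
The Lagrangian $\ker\psi$ meets $P_e$ in zero in every fibre. So its intersection with $P_e^\perp=\ext2N\oplus P_e$ projects isomorphically to a Lagrangian of $\ext2N$. This Lagrangian is $\ker\bar A$, and hence $\bar A$ is onto.

Locally, extend $P_e$ to a Lagrangian $L$ complementary to $\ker\psi$. Then $\mathbb S\cong\bigwedge L$, and the annihilated line is spanned by $1$. So this line maps isomorphically onto the line of $\mathbb S/P_e\mathbb S$ annihilated by $\ker\bar A$. Since $P_e\cdot M=M^*$ and $P_e\cdot M^*=\ker e$, contraction with $e$ identifies $\mathbb S/P_e\mathbb S$ with $N\oplus N^*$. The annihilator of a nowhere zero $\phi\in N^*$ is $\ext2\ker\phi$. This gives the bijection. The last claim follows from \eqref{eq:spin}.
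\end{proof}

Formula \eqref{eq:spin} and the lemma also hold with $N$ and $M$ exchanged. We need two more facts.

\begin{lem}\label{lem:aux}
\begin{enumerate}
\item If $\grade I_3(c)\ge3$, then $0\to\ext2P\to P\otimes F\to S^2F$ is exact. An element of $S^2F$ that lies in the image over a big open set lies in the image over $R$.
\item Consider a family of maps $C:\ext2M\to F$ over a smooth variety. Suppose that it has corank $\ge1$ in codimension at least one, and corank $\ge2$ in codimension at least three. Then the pairs $(C,e)$ with $C$ not injective on $P_e$ have codimension at least three.
\end{enumerate}
\end{lem}

\begin{proof}
(1) On $D(I_3(c))$ the complex resolves the locally free sheaf $S^2(\coker c)$. Apply \eqref{eq:van}.

(2) A nonzero $a\in\ext2M$ lies in $P_e$ only if $\partial_ea=0$. This imposes at least two linear conditions on $e$.
\end{proof}

The hypothesis of (2) holds when $C$ has the corank of a generic $3\times3$ matrix.

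\subsection{The move given by spinors}

Let $M=R^4$. Where $v\ne0$, put $N=\ker v$, oriented by $\partial_v(e_1\wedge\dots\wedge e_5)$. For $A:\ext2V\to F$, the Pfaffian of $A|_{\bigwedge^2N}$ is
$$\Pf_v(A)=\sum_{i=1}^5(-1)^{i-1}v(e_i)\Pf_{\hat\imath}(A),$$
where $\Pf_{\hat\imath}$ omits $e_i$. An \emph{orthogonal datum} consists of:
\begin{itemize}
\item a form $v\in V^*$ with $\grade I_1(v)\ge3$;
\item maps $A:\ext2V\to F$ and $C:\ext2M\to F$ with $\Pf_v(A)+\Pf(C)=0$;
\item a spinor $s$ for $\psi=(A|_{\bigwedge^2N},C)$, over a big open set on which $v\ne0$ and $\psi$ is onto.
\end{itemize}
Again we allow the big open set to shrink. The map $\mathbf w:F\to V\otimes M$ extends over $R$, and $\SL(V)\times\SL(M)$ acts on orthogonal data.

Take $e=u_4^*$, and identify $P$ with $P_e$ using the basis $u_2\wedge u_3$, $u_3\wedge u_1$, $u_1\wedge u_2$. A quadruple $(v,m,w,c)$ is \emph{attached} to the datum if $c=C|_P$, $w=\mathbf w_e$, and
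\begin{equation}\label{eq:att}
wA=\partial_{v'}+m\,\partial_v\quad\text{on }\ext2V\quad\text{for some }v'\in V^*.
\end{equation}
By \eqref{eq:spin}, this forces $v'|_N=s_e$.

\begin{lem}\label{lem:att}
\begin{enumerate}
\item Every solution is attached to an orthogonal datum. The map $A$ is unique up to adding $cX$, with $X:\ext2V\to P$ arbitrary. Given $A$, the matrix $c'=(C_{14},C_{24},C_{34})$ is unique up to adding $cY$, with $Y$ an arbitrary alternating matrix. Then $s$ is unique.
\item If a datum has $\grade I_3(C|_P)\ge3$, then attached quadruples exist and are solutions. They differ exactly by adding $u\otimes v$ to $m$, with $u\in V$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the identity $\phi\,\partial_{\phi'}=\phi'\wedge\phi$ on $\ext2V$.

(1) Since $vm^2$ kills $K$, we have $vm^2=\tau\,vm+\tau'v$ on $\Omega$, and hence over $R$. Applying $v$ and $vm$ shows that $v'=vm-\tau v$ is the only form for which $\partial_{v'}+m\partial_v$ maps into $K$. As \eqref{eq:B} is acyclic, a map $A$ satisfying \eqref{eq:att} exists, with the stated ambiguity.

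On $\Omega$, the map $w$ identifies $\bar A:\ext2N\to F/c(P)$ with $\partial_{v'}:\ext2N\to K$. So $\bar A$ is onto, with Lagrangian kernel $\ext2K$, and $\Pf(\bar A)=0$. Since $\Pf(C)=\sum c_jc_j'$, Lemma \ref{lem:aux}(1) gives the existence and the ambiguity of $c'$. By Lemma \ref{lem:spin} there is a unique $s$ with $s_e=v'|_N$. Then $\mathbf w_e=w$, since the two maps agree on $A(\ext2N)$ and on $c(P)$.

(2) By Lemma \ref{lem:spin}, the sequence $0\to P\to F\to N\xrightarrow{s_e}\OO\to0$ is exact on a big open set. The form $s_e$ extends to $D(I_1(v))$, and it lifts to some $v'\in V^*$ by \eqref{eq:van}. The map $wA-\partial_{v'}$ kills $\partial_v(\ext3V)$. Since $H^2(v)=0$, it equals $m\partial_v$ for some $m$. Applying $v$ and $v'$, and using $H^1(v)=0$, we get $vm-v'\in Rv$ and $v'm\in Rv$. So the quadruple is a solution. Changing $v'$ by a multiple of $v$ changes $m$ by a scalar, and $m\partial_v=0$ if and only if $m=u\otimes v$.
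\end{proof}

Two solutions are partners for the \emph{second move} if they are attached to data in the same $\SL(M)$-orbit.

\begin{lem}\label{lem:move2}
This is a symmetric move, and generic partners of strong solutions are strong.
\end{lem}

\begin{proof}
Take the datum of Lemma \ref{lem:att}(1) with generic $X$ and $Y$. Apply the generic element of $\SL(M)$, and take the attached quadruple with generic $u$. To use Lemma \ref{lem:att}(2), we must show that $I_3(C|_{P_e})$ has grade at least three when $e$ is generic.

Work over a point of $\Omega$. Let $X_j^\sharp\in\ext2N$ correspond, under the quadratic form, to the restriction of the $j$-th row of $X$. Modulo $S^2(c(P))$,
$$\Pf_v(A+cX)\equiv\Pf_v(A)+\sum_jc_j\,A(X_j^\sharp).$$
So $c_j'$ changes by $-\bar A(X_j^\sharp)$ in $F/c(P)$. As $\bar A$ is onto, $C$ has the corank of a generic $3\times3$ matrix, and Lemma \ref{lem:aux}(2) gives codimension at least three. Over the other primes of depth two, $C$ is injective on $P_e$ for $e=u_4^*$. This proves the bound.

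The form $v$ is unchanged. Over $\Omega$, the map $\mathbf w_e$ can vanish only where $C$ is not injective on $P_e$. If the given solution is strong, then $\mathbf w_{u_4^*}\ne0$ at all primes of depth two. So the generic partner is strong.
\end{proof}

\subsection{Weights}

Let $\ft=\QQ^9$, with coordinates $(a_1,\dots,a_6;b_1,b_2,b_3)$, and let $\omega$ be one third of their sum. We assign weights as follows:
$$v(e_i):\ a_i,\qquad m_{ij}:\ a_6+a_j-a_i,\qquad\text{row $i$ of }w:\ \omega-a_i,\qquad c_j:\ b_j.$$

In a cubic datum, $T_{ij}$ then has weight $a_6+a_j-a_i$, and row $i$ of $w_{e_j^*}$ has weight $\omega+a_6-a_i-a_j$, for $i,j\le6$. Put $\alpha_i=a_{i+1}-a_i$ for $1\le i\le5$. For $i\le4$, exchanging $e_i$ and $e_{i+1}$ swaps $a_i$ and $a_{i+1}$. Exchanging $e_5$ and $e_6$ replaces $v$, up to signs, by $(T_{51},\dots,T_{54},T_{56})$, and replaces $w$ by $w_{e_5^*}$. Its effect on types is
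$$\lambda\longmapsto\lambda+\alpha_5(\lambda)\,(1,1,1,1,2,0;0,0,0).$$

In an orthogonal datum, $A(e_i\wedge e_j)$ has weight $a_6+a_i+a_j-\omega$. So $\Pf_v(A)$ has weight $\nu=a_6+\omega-b_1-b_2-b_3$, and $c_j'$ has weight $\nu-b_j$. Put
$$\alpha_6=\nu-b_1-b_2,\qquad\alpha_7=b_2-b_3,\qquad\alpha_8=b_1-b_2.$$
Permuting $u_1,u_2,u_3$ permutes the $b_j$. Exchanging $u_3$ and $u_4$ replaces $c_1,c_2$ by $\pm c_2',\pm c_1'$ and leaves $v$ and $A$ alone. Since $\mathbf w_{u_3^*}(C_{13})=\mathbf w_{u_4^*}(C_{14})$, it raises the weight of $w$ by $\alpha_6$. By \eqref{eq:att} it does the same to $m$. Its effect on types is
$$\lambda\longmapsto\lambda+\alpha_6(\lambda)\,(0,0,0,0,0,1;1,1,0).$$

These eight transformations are reflections, with independent roots $\alpha_i$ and independent coroots $\alpha_i^\vee$. We have $\alpha_6(\alpha_5^\vee)=-2$ and $\alpha_5(\alpha_6^\vee)=-1$, and the diagram is
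$$\alpha_1-\alpha_2-\alpha_3-\alpha_4-\alpha_5\Leftarrow\alpha_6-\alpha_7-\alpha_8 .$$
The last five nodes form $F_4^{(1)}$, with null root $\delta=2\alpha_4+4\alpha_5+3\alpha_6+2\alpha_7+\alpha_8$.

Let $J_0=I_1(v)$ and $\lambda^*=(4,4,4,4,4,4;3,3,3)$. All the roots vanish on $\lambda^*$, so the coordinates of $\SL(E)$ and $\SL(M)$ have degree zero on it. The parameters $h$, $X$, $Y$ and $u$ have degrees $-3$, $-2$, $0$ and $0$. This proves (A).

Let $\sigma_0$ be the following strong solution over $k$. Take $v=e_5^*$ and $m=e_5\otimes e_4^*$. Let $w$ send the first three basis vectors of $F$ to $e_1,e_2,e_3$ and kill the other three, and let $c$ be the inclusion of those three. This solution has type
$$\lambda_0=(-1,-1,-1,-1,0,1;0,0,0).$$
After any permutation of the first five coordinates of $\lambda_0$, we have $\alpha_6=\alpha_7=\alpha_8=0$ and $\delta=4-2a_4-2a_5>0$. The images of $\alpha_4^\vee,\dots,\alpha_8^\vee$ under these permutations span the space of all coroots. This space is the hyperplane $b_1+b_2+b_3=2a_6$, which does not contain $\lambda_0$. Lemma \ref{lem:weyl} gives (B).

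\subsection{Passing to resolutions}

It remains to prove (C). Let $V_0=\langle e_1,\dots,e_4\rangle$. For a resolution $\FF$ with ranks $(1,3,3,1)$, identify
$$F_4=\ext4V_0,\qquad F_3=\ext3V_0,\qquad F_2=F,\qquad F_1=M.$$
Then $d_4=\partial_x$ for a form $x\in V_0^*$. If $v$ extends $x$, the form $\epsilon=e_5^*|_N$ is nowhere zero on $U_4$. There $Q=\ext2\ker\epsilon$ equals $\partial_x(F_3)\cong\coker d_4$. We say that an orthogonal datum \emph{lies over} $\FF$ if
\begin{equation}\label{eq:over}
v|_{V_0}=x,\qquad d_3=A\,\partial_x,\qquad d_2=\mathbf w_\epsilon .
\end{equation}

\begin{lem}\label{lem:over}
Orthogonal data lying over $\FF$ exist. They are parametrized by a unit and by the general solutions of three successive linear systems. In particular, $C$ may be changed by an arbitrary map $d_3X$.
\end{lem}

\begin{proof}
Use \eqref{eq:spin} and Lemma \ref{lem:spin} with $N$ and $M$ exchanged. For a datum over $\FF$, the form $y=s_\epsilon$ generates $E_1^*\cong R$, and $d_2C=\partial_y$. Conversely, let $y$ generate $E_1^*$. Suppose that $v,A,C$ satisfy $d_2C=\partial_y$, the first two equations of \eqref{eq:over}, and the Pfaffian equation. Then $\psi$ is onto over $U_2$, there is a unique spinor with $s_\epsilon=y$, and $\mathbf w_\epsilon=d_2$.

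The generator $y$ is unique up to a unit. Since $\im d_2=\ker y$, the map $C$ exists and is unique up to $d_3X$. Since $x$ has grade at least four, there is $\kappa=A|_{\bigwedge^2V_0}$ with $d_3=\kappa\partial_x$, unique up to $h\partial_x$ with $h:V_0\to F$. What remains to be chosen is $\xi=v(e_5)$ and $B=A(\cdot\wedge e_5)$, which we regard as an element of $V_0^*\otimes F\cong F_3\otimes F$. The Pfaffian equation reads
\begin{equation}\label{eq:xi}
\xi\Pf(\kappa)+d_3\cdot B=-\Pf(C)\quad\text{in }S^2F.
\end{equation}
Its left side vanishes for $(\xi,B)=(x(e_i),\kappa(\cdot\wedge e_i))$, as one sees by substituting $e_i$ for $e_5$ in $\partial_v(e_1\wedge\dots\wedge e_5)$.

On $U_4$, let $\mathcal I\subseteq S^2F$ be the image of $Q\otimes F$. The last observation shows that $\Pf(\kappa)$ is a section of $\mathcal I$. Over $U_2$, the map $\ext2M\to F/\im d_3$ kills the Lagrangian $\ext2\ker y$. So Lemma \ref{lem:aux}(1), applied locally on $U_4$, shows that $\Pf(C)$ is a section of $\mathcal I$ and that
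$$0\to\ext2Q\to Q\otimes F\to\mathcal I\to0$$
is exact. By \eqref{eq:van}, we have $H^0(U_4,Q)=\coker d_4$ and $H^1(U_4,Q)=0$. Also $\ext2Q\cong Q^*=\ker d_4^*$. Therefore
$$H^0(U_4,\mathcal I)\big/\,d_3\cdot(F_3\otimes F)\ \cong\ H^1(U_4,\ext2Q)\ \cong\ R/I_1(x).$$

The class of $\Pf(\kappa)$ generates this module. Indeed, by naturality it is the image of the corresponding class for $R=k[x_1,\dots,x_4]$, $F=\ext2V_0$ and $\kappa=\mathrm{id}$. That class is a nonzero element of $k$, since $\Pf(\mathrm{id})$ has constant coefficients and $d_3$ has linear entries.

So \eqref{eq:xi} is solvable, and solutions of the homogeneous equation have $\xi\in I_1(x)$. Modulo the four solutions above we may take $\xi=0$. Then $B$ gives a section of $\ext2Q$, and these sections are generated by $\ext2F_3$, by Lemma \ref{lem:pi}(2). Thus the remaining solutions are generated by the images of $\ext2F_3$ and $F_4\otimes F$.
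\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:neg}(d)]
Let the partners of $\FF$ be the solutions attached to an $\SL(V)\times\SL(M)$-translate of a datum over $\FF$. Take the general datum of Lemma \ref{lem:over} and the generic translate. Over $U_2$, the map $C+d_3X$ is onto modulo $\im d_3$, so it has the corank of a generic $3\times3$ matrix, and Lemma \ref{lem:aux}(2) applies. Over the other primes of depth two, $d_3$ has rank three, so $C+d_3X$ is injective on $P_e$ for general $X$. Hence Lemma \ref{lem:att}(2) applies and gives a generic partner.

Now take a descendant. It is strong by Lemmas \ref{lem:move1} and \ref{lem:move2}. Take its general datum from Lemma \ref{lem:att}(1), and apply the generic element of $\SL(V)$. Define $x$, $d_3$ and $d_2$ by \eqref{eq:over}, and put $d_4=\partial_x$. Let $d_1$ have first row $s_\epsilon$ and all other rows zero.

Where $v\ne0$, the form $x$ vanishes in codimension four. As $\grade I_1(v)\ge4$, we get $\grade I(d_4)\ge4$. On $U_4$, the map $d_3$ has rank three exactly where $A+cX$ is injective on $Q$. The count just made applies with $N$, $A+cX$ and $\Omega$ in place of $M$, $C+d_3X$ and $U_2$. It gives $\grade I(d_3)\ge3$. By Lemma \ref{lem:spin}, the sequence
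$$0\to F_4\to F_3\to F_2\to F_1\xrightarrow{s_\epsilon}\OO\to0$$
is exact on a big open set. So we have constructed a resolution, and the descendant is one of its partners. This proves (C), and Proposition \ref{prop:crit} applies.
\end{proof}

\section{Proof of the classification and consequences}\label{sec:end}

\begin{lem}\label{lem:mono}
Consider two formats with $r_0'=r_0$ and $r_i'\le r_i$ for all $i$, where ranks beyond the length are zero. If the format with ranks $r_i$ has a weakly generic resolution over a Noetherian ring, then so does the format with ranks $r_i'$.
\end{lem}

\begin{proof}
Let $\FF$ be weakly generic over $\Rh$. Let $\mathbb T$ be the direct sum of the identity maps of $R^{r_i-r_i'}$, placed in degrees $i$ and $i-1$. Invert in $\Rh$ the determinants of the blocks of $\FF$ that occupy the positions of these identity maps. Gaussian elimination then splits off a trivial complex. It leaves a resolution $\FF'$ of the smaller format, whose differentials are Schur complements. A homomorphism taking $\FF$ to $\mathbb G\oplus\mathbb T$ factors through this localization and takes $\FF'$ to $\mathbb G$.
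\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (1) implies (2). Assume (3). For $n=1$ a matrix of indeterminates is generic. For $n=2$ a finitely generated generic ring was constructed in \cite{H75}. For $n=3$, Weyman's generic ring is finitely generated when $T_{r_1+1,\,r_2-1,\,r_3+1}$ is a Dynkin diagram \cite{W18}, and this is the stated inequality. The other cases are Theorem \ref{thm:pos}. So (1) holds.

Suppose that (3) fails. By Lemma \ref{lem:mono}, it is enough to show that $(r_1,\dots,r_n)$ dominates one of the sequences in Theorem \ref{thm:neg}. For $n=3$, a triple with $\frac1p+\frac1q+\frac1r\le1$ dominates a permutation of $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$.

For $n\ge4$ the ranks dominate $(1,2,3,1)$. If $(r_1,r_2,r_3)\ne(1,2,3)$, they dominate $(2,2,3,1)$, $(1,3,3,1)$ or $(1,2,4,1)$. Otherwise $n\ge5$, and so $r_4\ge4$. Then $r_4\ge5$ or $r_5\ge2$, the latter being automatic when $n\ge6$. So the ranks dominate $(1,2,3,5,1)$ or $(1,2,3,4,2)$.
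\end{proof}

The non-existence argument works over $k=\QQ$, and $\Rh\otimes_{\mathbb Z}\QQ$ is a localization of $\Rh$. So it also applies to Hochster's question over the integers.

\begin{cor}
Consider an essential format outside the list of Theorem \ref{thm:main}. No resolution over a Noetherian $\mathbb Z$-algebra specializes to all resolutions of that format over regular local $\QQ$-algebras.
\end{cor}

Finally, consider an arbitrary format. Let $n'$ be the least $i$ with $r_i<i$, or $n'=n$ if no $i\le n$ has this property. The ranks $r_0,\dots,r_{n'}$ define an essential format, which we call the \emph{truncation}.

\begin{cor}\label{cor:all}
Let $k=\CC$. A format has a resolution over a Noetherian ring that specializes to all resolutions of that format over Noetherian local rings if and only if its truncation is in the list of Theorem \ref{thm:main}.
\end{cor}

\begin{proof}
The condition is necessary by Lemma \ref{lem:mono} and Theorem \ref{thm:main}. Conversely, by the syzygy theorem, a resolution of this format over a Noetherian local ring resolves a module of projective dimension at most $n'$. So it is isomorphic to the direct sum of a resolution of the truncated format and a fixed trivial complex. Add that trivial complex to a generic resolution of the truncation over a finitely generated algebra, and apply generic invertible changes of basis.
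\end{proof}

\end{document}
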